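# Minimal foliations by hyperbolic surfaces in every homotopy class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every oriented 2-plane field on a closed connected oriented manifold of dimension at least 25 is homotopic to a smooth minimal foliation by hyperbolic surfaces. The foliation has no invariant transverse measure, its generic leaf is a disk, and every open orientable surface is one of its leaves. The main step is an h-principle that produces handles with trivial holonomy in all leaves. It rests on a flexibility property of flows transverse to a non-integrable hyperplane field, which is proved in the appendix.

## 1. Introduction

A two-dimensional foliation of a closed manifold is *minimal* when each leaf is dense. It is a *foliation by hyperbolic surfaces* when the leaves carry metrics of curvature $-1$ that vary continuously in the transverse direction. The same definitions apply to compact laminations.

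Every surface is a leaf of a foliation of a closed 3-manifold, by Cantwell and Conlon [CC]. Gusmão and Meniño [GM] placed any countable family of open orientable surfaces in a minimal foliation of a suitable Seifert manifold. Alvarez, Brum, Martínez and Potrie [ABMP] built a minimal lamination by hyperbolic surfaces which has a disk as generic leaf and contains all open orientable surfaces at once. Blanc had announced a similar example without the hyperbolic structure (see [ABMP]), and other generic leaves are treated in [AB]. The lamination of [ABMP] is a solenoid, with Cantor transversals. Our purpose is to find out on which *manifolds* the same phenomenon occurs.

In dimension three there are strong restrictions. By Novikov's theorem, a minimal foliation already forces the fundamental group to be infinite. In higher dimensions, Thurston [T1] proved that every 2-plane field is homotopic to a foliation. However, he fills the holes of his construction with families of Reeb components, which contain torus leaves (see [MV], [Sc], [M2]). Meigniez [M1] obtained minimal foliations in every homotopy class in codimension one, for leaves of dimension at least three. We have found no such theorem in the literature for leaves of dimension two, either for minimal or for hyperbolic foliations. We show that in high dimension the plane field is the only obstruction.

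**Theorem A.** *Let $M$ be a closed connected oriented manifold of dimension $n\ge 25$. Every oriented 2-plane field on $M$ is homotopic to the tangent field of a $C^\infty$ foliation $\mathcal F$ with the following properties.*

1. *$\mathcal F$, and every foliation $C^1$-close to it, is minimal and has no invariant transverse measure. In particular $\mathcal F$ is a foliation by hyperbolic surfaces.*
2. *The generic leaf of $\mathcal F$ is a disk.*
3. *Every noncompact connected orientable surface is homeomorphic to a leaf of $\mathcal F$.*

For instance, when $n\ge25$ the sphere $S^n$ carries such a foliation exactly when $n\equiv3 \pmod 4$. The theorem also applies to the homotopy class of the foliation of $S^2\times N^{n-2}$ by spheres.

Let $q=n-2$, and let $\Sigma_g$ be the compact surface of genus $g$ with one boundary circle. A *complete system of genus $g$* is a finite family of disjoint embedded products $\Sigma_g\times U_l$, with $U_l$ a closed $q$-ball, such that each $\Sigma_g\times\{u\}$ lies in a leaf and each leaf meets some $\Sigma_g\times\operatorname{Int}U_l$. Theorem A follows from the next two statements.

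**Theorem B.** *Under the hypotheses of Theorem A, and for every $g$, the plane field is homotopic to a $C^\infty$ foliation with a complete system of genus $g$.*

**Theorem C.** *An oriented two-dimensional foliation of a closed connected manifold, of any codimension $q\geq1$, which has a complete system of genus $q+2$ is a $C^\infty$ limit of foliations satisfying (1), (2) and (3).*

Theorem B is the heart of the paper. Its proof uses Asimov's round handles, Gromov's directed embeddings, the Borel–Smale nilmanifold and the uniform perfectness of diffeomorphism groups. Theorem C adapts the trees of stabilized subsurfaces of [ABMP], with small changes of holonomy in place of finite coverings.

**Remark 1.1.** The bound 25 is what we need to embed a certain 11-manifold, with room to spare. We do not expect it to be sharp, and we do not settle Theorem A for $4\le n\le24$.

**Organization of the paper –** Section 2 fixes the vocabulary and recalls known results. Section 3 gives two examples and the plan of the construction. Section 4 contains the tools for changing a foliation along a hypersurface. In Section 5 we foliate cobordisms, and in Section 6 we grow prescribed surfaces inside leaves. The theorems are proved in Section 7.

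## 2. Preliminaries

### 2.1. Traces and blocks

**Conventions –** Everything is $C^\infty$, and foliations are oriented and two-dimensional. They are compared through their tangent fields. A *flow* is a nonsingular vector field, up to a positive factor. A foliation transverse to a co-oriented hypersurface induces a flow on it, called its *trace*. Two foliations on the two sides of a hypersurface with the same trace glue smoothly, by means of collars tangent to the leaves.

**Blocks –** A *block* is an embedded product $S\times U$ whose plaques $S\times\{u\}$ lie in leaves. Here $S$ is a compact connected surface with boundary and $U$ is a closed $q$-ball. To *shrink* a block is to replace $U$ by a smaller ball.

A *connection* on $S\times U$ is a plane field transverse to the fibers $\{x\}\times U$ and horizontal near $S\times\partial U$. It is *flat* if it is integrable. Connections over a curve are defined in the same way. Connections form a convex set, so changing them does not change homotopy classes of plane fields.

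**Lemma 2.1.** *For $g\ge2$, every connection on $\partial\Sigma_g\times U$ extends to a flat connection on $\Sigma_g\times U$ which is horizontal over a subsurface $\Sigma_{g-2}\subset\operatorname{Int}\Sigma_g$.*

*Proof.* The connection defines an element $h$ of the universal cover $G$ of $\mathrm{Diff}_c(\operatorname{Int}U)_0$. It has a flat extension over $\Sigma_2$ if $h$ is a product of two commutators in $G$.

The group $G$ is perfect [T2]. So $h$ lies in the commutator subgroup of the group $G'\subset G$ of isotopies supported in some smaller ball. There is an element of $G$ whose iterates take this ball to pairwise disjoint balls, and the corresponding conjugates of $G'$ commute. In this situation every element of $[G',G']$ is a product of two commutators in $G$, by [BIP, Theorem 2.2].

Finally, make the extension horizontal over a small disk and replace that disk by $\Sigma_{g-2}$. ∎

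Every leaf of this connection in $\Sigma_g\times\operatorname{Int}U$ meets $\Sigma_{g-2}\times\operatorname{Int}U$.

**Twisting –** Let a finitely generated free group act on $\operatorname{Int}U$ with compact support, the generators being $C^\infty$-close to the identity. Joining the generators linearly to the identity gives a connection over a wedge of circles, trivial near the vertex. Pull it back by a map from $S$ to the wedge which sends a neighbourhood of $\partial S$ to the vertex. Inserting the resulting flat connection in the block $S\times U$ is a small perturbation of the foliation, which we call a *twist*.

### 2.2. Invariant measures and holonomy

Suppose that a foliation of a closed manifold has no invariant transverse measure. Then it is a foliation by hyperbolic surfaces [Ca]. Moreover some exact 2-form is positive on its leaves [Su]. By Stokes' theorem there is a constant $C$ such that
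$$\operatorname{area}(K)\le C\operatorname{length}(\partial K)\tag{2.1}$$
for every compact subsurface $K$ of a leaf. The same constant works for all nearby foliations.

Leaves without holonomy form a residual set [EMT]. By Reeb stability, a compact connected subsurface with boundary of such a leaf is a plaque of a block.

### 2.3. A solvmanifold

We use a variant of Borel's example in [Sm]. Let $\mathrm{Heis}$ be $\mathbb R^2\times\mathbb R^2\times\mathbb R$ with the product
$$(x,y,z)(x',y',z')=(x+x',\,y+y',\,z+z'+x\cdot y').$$
The two real embeddings of $\mathbb Z[\sqrt2]$ make $\mathrm{Heis}(\mathbb Z[\sqrt2])$ a cocompact lattice in $\mathrm{Heis}\times\mathrm{Heis}$. Let $\delta_t(x,y,z)=(e^tx,e^ty,e^{2t}z)$. The automorphism $(\delta_t,\delta_{-t})$ preserves the lattice when $e^t=3+2\sqrt2$. We obtain a closed quotient $A$ of $\mathbb R\ltimes(\mathrm{Heis}\times\mathrm{Heis})$, of dimension 11. It is parallelized by left-invariant fields.

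Let $X$ be the field generating the center of the first factor. Let $T$ generate $\mathbb R$, with the sign chosen so that
$$[T,X]=-2X,$$
and let $\Phi_t$ be the flow of $T$. Let $\alpha$ be the 1-form dual to $X$ in the standard frame. We need three facts.

- **(A1)** $\Phi_t$ multiplies $X$ by $e^{2t}$. For $t\geq 0$ it multiplies the other fields of the frame by at most $e^t$.
- **(A2)** $d\alpha$ has rank 4 on $\ker\alpha$.
- **(A3)** $A\times\mathbb R^{12}$ embeds in $\mathbb R^{23}$. Indeed, the normal bundle of a Whitney embedding is stably trivial and has rank larger than $\dim A$.

We keep the names $X,T,\alpha$ on any product $A\times D$.

## 3. Illustrative examples

### 3.1. Products

Let $Q$ be a closed connected $q$-manifold covered by the interiors of $k$ balls, and let $\Sigma$ be a closed surface of genus at least $k(q+2)$. The product foliation of $\Sigma\times Q$ has a complete system of genus $q+2$. So Theorem C is not vacuous in any codimension.

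### 3.2. An invariant set which leaks

Let $P$ be a closed manifold and let $(w_1,w_2)$ be coordinates on the disk $D^2$. On $A\times P\times D^2$ consider
$$Y=T+2(w_1\partial_{w_1}+w_2\partial_{w_2}),\qquad X_\varepsilon=X+\varepsilon\partial_{w_1}.$$
Since $[Y,X_\varepsilon]=-2X_\varepsilon$, these fields span a foliation transverse to the boundary. For $\varepsilon=0$ the set $\{w=0\}$ is saturated. For $\varepsilon\ne0$ every leaf reaches the boundary. The trace on the boundary depends smoothly on $\varepsilon$.

### 3.3. The general construction

One can foliate a cobordism from the bottom upwards, putting in handles along the way, provided that one gives up all control of the trace at the top. The difficulty is to close up.

We shall arrange that the top is a product $A\times D$, followed by a slab which leads back to the bottom. By (A1) and (A2), the uncontrolled trace is isotopic to a flow $C^0$-close to $X$. The remaining error is absorbed by the handles at the bottom. This is not circular, because the genus in Lemma 2.1 does not depend on the error. One invariant set without handles is left, and it is made to leak as in §3.2.

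## 4. Toolbox for changing traces

### 4.1. Straightening a flow

The next lemma is proved in Appendix A.

**Lemma 4.1.** *Let $N$ be a compact manifold and $\alpha$ a nonsingular 1-form such that $d\alpha$ has rank at least 4 on $\ker\alpha$. Let $Z_\tau$, $\tau\in[0,1]$, be a path of flows, constant near $\partial N$, with $\alpha(Z_0)>0$. Then there are an isotopy $\varphi_\sigma$ supported in $\operatorname{Int}N$ and a path $\tau(\sigma)$ from 0 to 1 such that $\alpha\big((\varphi_\sigma)_*Z_{\tau(\sigma)}\big)>0$ for all $\sigma\in[0,1]$.*

**Proposition 4.2.** *Let $D$ be a compact manifold. Let $Z_\tau$ be a path of flows on $A\times D$, equal to $X$ near the boundary, with $Z_0=X$. There is an isotopy $\varphi_\sigma$ supported in the interior such that:*

- *$X'=(\varphi_1)_*Z_1$ is as $C^0$-close to $X$ as we wish;*
- *the loop formed by $Z_\tau$, by $(\varphi_\sigma)_*Z_1$ and by the segment from $X'$ to $X$ is contractible among flows equal to $X$ near the boundary.*

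*Proof.* Begin with the isotopy of Lemma 4.1. It takes $Z_1$ to a flow $Z'$ with $\alpha(Z')>0$. This flow equals $X$ outside $A\times K$ for some compact $K\subset\operatorname{Int}D$.

Continue with $\Psi_t(a,d)=(\Phi_{t\chi(d)}(a),d)$, where $\chi$ is supported in $\operatorname{Int}D$ and equals 1 near $K$. It preserves the direction of $X$. On $A\times K$, (A1) gives
$$(\Psi_t)_*Z'=e^{2t}\,\big(\alpha(Z')\circ\Psi_{-t}\big)\,X+O(e^t).$$
So $(\Psi_t)_*Z'$ stays $\alpha$-positive, and its direction converges uniformly to $X$.

The square $(\sigma,\tau)\mapsto(\varphi_\sigma)_*Z_\tau$ deforms the initial part of the loop to the $\alpha$-positive path of Lemma 4.1. The loop then lies in the convex set of $\alpha$-positive flows. ∎

### 4.2. Concentrating a $C^0$-small error

A *flow box* is an embedded $[-1,1]\times U$ in which the flow is parallel to the first factor.

**Lemma 4.3.** *Let $D\subset\operatorname{Int}D'$ be compact manifolds of the same dimension. There are finitely many disjoint flow boxes $b_l\subset A\times\operatorname{Int}D'$ of $X$, whose interiors meet every orbit in $A\times D$, with the following property.*

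*Let $X'$ be a flow sufficiently $C^0$-close to $X$, and equal to $X$ outside $A\times D$. Then $A\times D'\times[0,1]$ has a foliation which is $C^0$-close to $\langle\partial_y,X\rangle$ and equal to it outside $A\times D\times[0,1]$. Its trace at $y=0$ is $X'$, and its trace at $y=1$ is $X$ outside a compact subset of $\bigcup\operatorname{Int}b_l$.*

*Proof.* Disjoint flow boxes meeting all orbits exist, as in [Wi].

There is a function $f$ supported in $A\times\operatorname{Int}D'$ such that $Xf=-1$ on $A\times D$, outside a compact subset of $\bigcup\operatorname{Int}b_l$. To see this, join a point $p\in A\times D$ to some $\operatorname{Int}b_l$ by an orbit segment, and thicken the segment to a flow box. If $\chi$ is supported near $p$, integrate $-\chi$ along this box and cut the primitive off inside $b_l$. Summing over a partition of unity gives $f$.

Let $\lambda(y)$ equal 0 near $y=0$ and 1 near $y=1$. Let $R(p,y)$ be the image of $p$ under the flow of $X$ at time $\lambda(y)f(p)$. The map $R$ is transverse to the orbits of $X$, and it pulls them back to the product foliation. By compactness it is also transverse to the orbits of every $X'$ close to $X$. It pulls these back to a foliation $C^0$-close to the product.

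The trace at $y=0$ is $X'$. Since $R$ preserves the $D'$ coordinate, nothing changes outside $A\times D\times[0,1]$. At a point $(p,1)$ with $Xf(p)=-1$ we have $dR(X)=0$, so the trace there is $X$. ∎

### 4.3. Absorbing a $C^\infty$-small error

**Lemma 4.4.** *Let $\mathcal F$ be a foliation of a compact manifold $W$, transverse to $\partial W$, with a complete system of genus $g\ge2$ in $\operatorname{Int}W$. Every flow sufficiently $C^\infty$-close to the trace of $\mathcal F$ is the trace of a foliation with a complete system of genus $g-2$. This foliation is close to $\mathcal F$ outside the blocks and is a connection on each block.*

*Proof.* Each point of $\partial W$ is joined to some $\partial\Sigma_g\times\operatorname{Int}U_l$ by an embedded leafwise arc which meets the blocks only at its end. Indeed, a plaque $\Sigma_g\times\{u\}$ with $u\in\partial U_l$ can be bypassed, because its boundary is connected.

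Thicken the arc to a block $[-1,1]\times[0,1]\times U$, which we call a *strip*. Its bottom lies in $\partial W$, its top lies in $\partial\Sigma_g\times\operatorname{Int}U_l$, and it is otherwise disjoint from the complete system. The interiors of finitely many bottoms cover $\partial W$. A partition of unity splits the change of trace into successive small changes, each supported in one bottom.

We perform these changes in turn, on the complement of the complete system. In the strip concerned, the current foliation is close to the product. So the vector field along $[0,1]$ lifts to a field tangent to the current leaves. Transport the new trace along this lift. The orbits issued from the support of the change stay away from the sides of the strip until they reach its top. We thus obtain a foliation which is close to the previous one and equal to it away from these orbits.

At the end, the trace on each $\partial\Sigma_g\times U_l$ is a connection, and nothing has changed near $\Sigma_g\times\partial U_l$. Fill in the blocks by Lemma 2.1. By compactness every leaf still enters some $\Sigma_g\times\operatorname{Int}U_l$, so it meets $\Sigma_{g-2}\times\operatorname{Int}U_l$. ∎

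## 5. Foliating admissible cobordisms

### 5.1. Formal foliations

**Definitions –** An *admissible cobordism* is a compact connected oriented $n$-manifold $V$ with corners, $n\ge8$, with the following properties.

- $\partial V$ consists of a nonempty bottom $\partial_-V$, a connected top $\partial_+V$, and a side $\partial(\partial_+V)\times[0,1]$ joining them.
- The map $\pi_1(\partial_+V)\to\pi_1(V)$ is onto.

A *formal foliation* on $V$ is a pair $(Y,Z)$ of pointwise independent vector fields such that $Y$ enters through the bottom and exits through the top, while $Z$ is tangent to both. Near the side we require product coordinates in which $Y$ is directed by $\partial_y$ and $Z$ is a fixed flow on the slices.

**Proposition 5.1.** *A formal foliation on an admissible cobordism is homotopic, relative to the bottom and to a neighbourhood of the side, to one which spans a foliation all of whose leaves meet the top.*

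*Suppose moreover that we are given $g$ and finitely many disjoint flow boxes $b_l=[-1,1]\times U_l\subset\operatorname{Int}\partial_-V$ of $Z$. Then the foliation can be chosen with disjoint blocks $\Sigma_g\times U_l$ which meet $\partial V$ exactly in $b_l$, where $[-1,1]$ is an arc of $\partial\Sigma_g$.*

### 5.2. Round handles

A *round handle of index $k$* is $S^1\times D^k\times D^{n-1-k}$, attached along $S^1\times\partial D^k\times D^{n-1-k}$. In coordinates $(\theta,s,u)$ it carries the field $\pm\partial_\theta-s\partial_s+u\partial_u$. The following is Asimov's theorem [A1, A2] with a bound on the indices. We include the argument because the bound is essential here.

**Lemma 5.2.** *There is a decomposition of $V$ into round handles of index at most $n-3$, such that $Y$ is homotopic relative to the boundary to a field which has the above form on the handles and is transverse to the levels elsewhere.*

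*Proof.* **The decomposition –** The pair $(V,\partial_+V)$ is 1-connected and $\partial_-V\ne\emptyset$. By handle trading [Wa], $V$ is built on its bottom with ordinary handles of indices $1,\dots,n-2$. Since $Y$ is nonsingular, there are as many handles of even index as of odd index.

We use the fundamental lemma of [A1]. It says that two handles of indices $k\geq1$ and $k+1$, attached to disjoint regions of one level, form a round handle of index $k$, provided the second is attached to a component met by the first. Also, a cancelling pair can be created along any trajectory crossing $V$, and its two handles can be placed at any two levels, in increasing order.

Consequently a handle of index $k\le n-4$ can be traded for a round handle of index $k$ and a handle of index $k+2$. Likewise a handle of index $k\ge4$ can be traded for a round handle of index $k-1$ and a handle of index $k-2$.

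First trade all the 1-handles, placing the new 3-handles above the round 1-handles. The levels containing ordinary handles are now connected. Take two ordinary handles of opposite parity. Trade them until the lower one has index $k\in\{2,3\}$ and the upper one has index $k+3$. A cancelling pair of indices $k+1,k+2$ then turns both into round handles. Repeating this gives the decomposition, and an adapted field $Y_1$.

**The homotopy class –** By the Pontryagin construction, homotopy classes of nonsingular fields relative to the boundary correspond to cobordism classes of closed curves whose normal bundle is identified with $TV/Y_1$. The curve is the locus where the field is opposite to $Y_1$. By admissibility, every curve can be moved into a level near the top.

Near a circle $c$ in that level, take coordinates $(\theta,z,y)$ with $Y_1=\partial_y$. On the $(z,y)$-space, deform $\partial_y$ in a compact set to a gradient-like field $v$ with a source and a saddle of stable dimension one on the $y$-axis. We require $v$ to be opposite to $\partial_y$ exactly on the segment between them. Let $\omega$ be a compactly supported function, equal to $1$ near one zero and to $-1$ near the other, with one simple zero on the segment.

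The field $v+\omega\partial_\theta$ adds round handles of indices 0 and 1. Its Pontryagin curve is $c$, framed by $\partial_z\mapsto\partial_z$ and $\partial_y\mapsto\pm\partial_\theta$. Both signs are available, so each oriented circle is realized with one of its two framings. For a small round circle, this framing turns once with respect to the bounding one. Adding such a circle therefore changes the framing of any other, and all classes are obtained. ∎

### 5.3. Making the second field invariant

We prove the first assertion of Proposition 5.1. Lift the homotopy of Lemma 5.2 to the pair $(Y,Z)$, and regard $Z$ as a nonvanishing section of $TV/Y$. Let $V_0\subset V_1\subset\cdots$ be the filtration by round handles, where $V_0$ is a collar on which the pair is a product.

Assume that $\langle Y,Z\rangle$ is integrable near $V_{i-1}$. The next handle, with core $\gamma$, is attached above a collar $N\times[0,1]$ of $N=\partial_+V_{i-1}$, on which $Y=\partial_y$. The handle retracts to a circle and $S^{n-2}$ is simply connected. So after a homotopy we may assume that $Z=\partial_{u_1}$ on the handle. On the collar, $Z$ is a path $Z_y$ of flows on $N$, constant near its ends.

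Consider
$$K=\{|s|=1,\ u=0\}\ \subset\ P=\{|s|=1,\ u_1=0\}\ \subset\ N.$$
The hypersurface $P$ is transverse to $Z_1$. Because the index is at most $n-3$, the submanifold $K$ has positive codimension in $P$. Choose a homotopy $G_t$ of hyperplane fields along $P$, starting at $TP$, with $G_t$ transverse to $Z_{1-t}$.

We apply Gromov's theorem on tangential homotopies [EM, Theorem 4.4.1]. It says that, after a small isotopy of $K$ in $P$, there is a $C^0$-small isotopy of a neighbourhood of $K$ in $P$ whose tangent planes are arbitrarily close to $G_t$ for all $t$. After shrinking $P$, we thus have an isotopy of hypersurfaces $P_y$ transverse to $Z_y$, with $P_1=P$.

Flowing along $Z_y$ for a short time gives embeddings $e_y:P\times(-\eta,\eta)\to N$. They send the last coordinate field to $Z_y$, and $e_1$ is the inclusion. Replace $Y$ in the collar by a field transverse to the levels which equals $\partial_y+\partial e_y/\partial y$ near the track of $K$. This is a convex homotopy, and the new $Y$ commutes with $Z$ near that track.

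The pair is now integrable on a neighbourhood of $V_{i-1}\cup W^s(\gamma)$. The backward flow of $Y$, slowed down so as to fix $V_{i-1}$, compresses $V_i$ into this neighbourhood. Pulling back by this isotopy makes the pair integrable on $V_i$, without changing the direction of $Y$. This completes the induction.

A forward orbit of $Y$ either reaches the top or converges to some $\gamma$. In the second case, move along $\partial_{u_1}$ near $\gamma$. This gives a point of the same leaf whose orbit passes above that handle. Hence every leaf meets the top.

### 5.4. Including the blocks

It remains to prove the second assertion. We describe the construction over one box $[-1,1]\times U$, with $Z=\partial_x$. Take a long collar of the bottom on which $(Y,Z)$ is a product, and foliate the layer $0\le y\le1$ by $\langle\partial_y,Z\rangle$.

**Domes –** Let $U^+$ be a ball slightly larger than $U$. For $i=1,2$, choose a dome
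$$\Omega_i=\{(u,y):u\in U^+,\ 1\le y\le h_i(u)\},$$
where $h_i=1$ on $\partial U^+$ and $h_i>1$ inside. Choose them so that neither contains the other.

The local modification in Lemma 5.2, with time reversed, gives a flow $Y_i$ on $\Omega_i$ which equals $\partial_y$ near the boundary and has an attracting closed orbit. Let $O_i\cong S^1\times D^q$ be a neighbourhood of this orbit with boundary transverse to $Y_i$. We place it outside the other dome. Its basin contains an open subset of the base. By inserting an isotopy just above the base, we arrange that the basin contains $U\times\{1\}$.

**Arches –** Take disjoint closed intervals $I_1<I_2<I_3<I_4$ in $(-1,1)$, and let $J_i$ be the convex hull of $I_i\cup I_{i+2}$. The two *arches*
$$\big((I_i\cup I_{i+2})\times\Omega_i\big)\ \cup\ (J_i\times O_i),\qquad i=1,2,$$
are disjoint. Foliate them by $\langle Y_i,\partial_x\rangle$.

For $u\in U$, each arch contains a band attached to the rectangle $[-1,1]\times\{u\}\times[0,1]$. The band rises from $I_i$ along the orbit of $u$, crosses over inside $J_i\times O_i$, and comes down to $I_{i+2}$. The two bands are interleaved, so together with the rectangle they form a $\Sigma_1$. As $u$ varies we obtain a block. With $g$ successive groups of four intervals we obtain the block $\Sigma_g\times U$.

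**Completing the foliation –** Let $C$ be the union of the layer and all the arches. Each upper face of $C$ is transverse to one of the two spanning fields and tangent to the other. At a corner, the sum of the corresponding outward fields points outward for all adjacent faces. After rounding corners, the upper boundary of $C$ is therefore transverse to the foliation. Every leaf of $C$ reaches it.

The manifold $C$ is obtained from the layer by attaching round handles of index one, that is, ordinary handles of indices 1 and 2. Hence $V'=\overline{V\setminus C}$ is admissible.

Let $C_0$ be the part of $C$ over $[-1,1]\times U^+$. On $\partial C_0$ take the leafwise field equal to $\partial_y$ on the bottom and sides, and pointing outward on the top. It extends to a nonvanishing leafwise field on $C_0$, since $H^2(C_0,\partial C_0)=H_{n-2}(C_0)=0$. Complete it to a positive frame of the leaves.

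The Stiefel manifold $V_{n,2}$ is $(n-3)$-connected. So this frame is homotopic to $(Y,Z)$ relative to the bottom and sides of $C_0$. Extending the homotopy gives a formal foliation on $V'$, to which §5.3 applies. This proves Proposition 5.1. ∎

## 6. Growing surfaces inside leaves

In this section the ambient manifold is closed and connected, and $q\ge1$.

### 6.1. Robust minimality

We use the familiar covering argument for iterated function systems.

**Lemma 6.1.** *A foliation with a complete system of genus $q+2$ has arbitrarily small perturbations $\mathcal F_0$ such that $\mathcal F_0$ has a block $\Sigma_1\times U$, and all foliations $C^1$-close to $\mathcal F_0$ are minimal and have no invariant transverse measure.*

*Proof.* Let $\Delta\subset\mathbb R^q$ be a simplex with barycenter 0 and vertices $v_0,\dots,v_q$. Identify each $\operatorname{Int}U_l$ with $\mathbb R^q$, and write $\Delta_l$ for the copy of $\Delta$ in one fiber. By compactness, we can choose the identifications so that every leaf meets some $\operatorname{Int}\Delta_l$. This is an open condition.

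Twist each block using $q+1$ of its handles, leaving the last handle untouched. Choose the holonomies to be
$$f_i(u)=(1-\varepsilon)u+2\varepsilon v_i$$
on a large closed ball $\mathbb B$. They are contractions of $\mathbb B$ into its interior. For small $\varepsilon$ we have $\Delta\subset\bigcup f_i(\operatorname{Int}\Delta)$: given a point, choose $i$ corresponding to its largest barycentric coordinate. These properties persist for nearby foliations.

Every point of $\Delta$ lies in the image of $\mathbb B$ under arbitrarily long words in the $f_i$. So a leaf meeting $\operatorname{Int}\Delta_l$ is dense in it, and hence in its saturation. These saturations are open and cover the manifold, and any two are equal or disjoint. By connectedness the foliation is minimal.

An invariant measure would then have full support, yet would give no mass to $\mathbb B\setminus f_0(\mathbb B)$. This is impossible. ∎

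Fix a neighbourhood $\mathcal U$ of $\mathcal F_0$ in which these conclusions and (2.1) hold.

### 6.2. Essential blocks

A compact subsurface of a leaf is *essential* if no component of its complement is relatively compact. A block is essential if all its plaques are.

This is a stable property. Suppose that $S\times\{u_0\}$ is essential. Attach to each of its boundary circles, on the outside, an embedded leafwise disk of area greater than $2C\operatorname{length}(\partial S)$. These disks persist for nearby $u$ and for nearby foliations which retain the plaque $S\times\{u\}$. By (2.1), that plaque is essential too.

A *configuration* consists of a foliation in $\mathcal U$, finitely many essential blocks, and a *reserve* block $\Sigma_1\times U_0$, all pairwise disjoint. We make two observations.

**(a)** An essential surface can be enlarged in its leaf by attaching to each boundary circle a surface with two boundary circles and any prescribed genus, and it remains essential. Indeed, by minimality, each complementary component contains infinitely many plaques of the reserve. Join some of them to the boundary by disjoint arcs.

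**(b)** Let $K$ be a compact connected subsurface of a leaf without holonomy, containing a plaque $S\times\{u\}$ of an essential block, with $u\in\operatorname{Int}U$. It meets each other block in finitely many plaques. So after shrinking all the blocks, $S\times U$ extends to a block $K\times U$ disjoint from the others.

**Lemma 6.2.** *Let $S\times U$ be an essential block of a configuration. Let $S'$ be obtained by gluing an annulus, a pair of pants or a two-holed torus to each boundary circle of $S$. After shrinking the blocks, we obtain a configuration in which $S\times U$ is extended to an essential block $S'\times U$.*

*Proof.* Apply (a) and (b) in a leaf without holonomy. To obtain a pair of pants, cut a two-holed torus into two pairs of pants, each containing one of its boundary circles, and keep the inner one. ∎

### 6.3. Unwrapping

The next lemma plays the role of the relative residual finiteness of [ABMP]. Surfaces carry base points, and leaves carry the metric induced by a fixed ambient metric.

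**Lemma 6.3.** *Let $S\times U$ be an essential block of a configuration, and let $R>0$. After shrinking the blocks and an arbitrarily small perturbation which retains them, we obtain a configuration in which $S\times U$ is extended to an essential block $S^*\times U$ such that:*

- *$S^*$ is $S$ with annuli attached;*
- *in each plaque, the distance from the base point to $\partial S^*$ exceeds $R$.*

*Proof.* Choose $u\in\operatorname{Int}U$ whose leaf $L$ has no holonomy, and let $H=\pi_1(S)$. The covering of $L$ associated with $H$ is $S$ with infinite annuli attached. Truncate them to get $S^*$, with boundary at distance more than $R+1$ from the base point. Let $K\subset L$ be a connected essential surface containing the image of $S^*$ in its interior.

By compactness, as in Scott's criterion [Sco], there is a finite set $\Gamma\subset\pi_1(K)\setminus H$ such that $S^*$ embeds in every covering of $K$ whose group contains $H$ and misses $\Gamma$.

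*Step 1. A map to a wedge of circles.* Since $S$ is essential, $\pi_1(K)$ has a free basis $x_1,\dots,x_m$ with $H=\langle x_1,\dots,x_r\rangle$. Let $\mathbb F$ be free on $a_i,b_i$ for $i\le m$, and let $\mathbb F_0$ be generated by those with $i\le r$. Define $\kappa(x_i)=[a_i,b_i]$. Then $\kappa^{-1}(\mathbb F_0)=H$.

The boundary circles of $K$ are sent to products of commutators. By (a), we can enlarge $K$ to a surface $K^+$ over which $\kappa$ extends and kills the boundary. Realize $\kappa$ by a map to a wedge of circles which sends a neighbourhood of $\partial K^+$ to the vertex and sends $S$ into the circles of $\mathbb F_0$. By (b) we may assume that $K^+\times U$ is a block disjoint from the others.

*Step 2. An action of $\mathbb F$.* We claim that $\mathbb F$ acts on $U$, with generators arbitrarily close to the identity, so that $\mathbb F_0$ acts trivially near $u$ and no element of $\kappa(\Gamma)$ fixes $u$.

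Remove from each reduced word of $\kappa(\Gamma)$ its longest suffix in $\mathbb F_0$. Consider all suffixes of the resulting nonempty words, including the empty suffix. Starting from the trivial action, we make the points $w(u)$ pairwise distinct, treating these suffixes $w$ by increasing length.

For $w=\ell w'$ with $\ell$ a letter, perturb $\ell$ near $w'(u)$. The points already placed are distinct and $w$ is reduced, so this value of $\ell$ has not been used. If $\ell\in\mathbb F_0$, then $w'$ is nonempty, so $w'(u)\ne u$ and $\ell$ remains the identity near $u$. The claim follows.

*Step 3. The twist.* Twist $K^+\times U$ by this action. The plaques of $S$ near $u$ are unchanged. Over $K$, the new leaf through $u$ is a covering whose group contains $H$ and misses $\Gamma$. It therefore contains an embedded copy of $S^*$, with trivial holonomy and with nearly the original metric. This gives the block. By stability, all the blocks are essential after a last shrinking. ∎

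## 7. Proof of main theorems

### 7.1. Proof of Theorem B

Let $\xi$ be the given plane field.

**The Euler class –** Let $s$ be a generic section of $\xi$, with zero set $Q$. The derivative of $s$ identifies $\xi|_Q$ with the normal bundle of $Q$. This gives a second monomorphism $\xi|_Q\to TM|_Q$, besides the inclusion. Since $\dim Q=n-2$, there is just one obstruction to a homotopy between them on each component of $Q$. It lies in $\pi_{n-2}(V_{n,2})$, which is generated by the fiber $S^{n-2}$.

We can remove this obstruction. Near a point of the component, write $s=(x_{n-1},x_n)$. Modify the first entry in a compact set, so that on $\{x_n=0\}$ it becomes a function $h(x_1,\dots,x_{n-1})$ with regular value 0. The obstruction changes by the degree of the Gauss map of $\{h=0\}$. Attaching to $\{h\le0\}$ a small handle of index 1 or 2 keeps the hypersurface connected. It changes the degree by one unit, with opposite signs in the two cases. So we can make the obstruction vanish.

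After a homotopy, $\xi$ is therefore tangent to the disks of a tubular neighbourhood $\mathcal N$ of $Q$. On $M_0=\overline{M\setminus\mathcal N}$ it is framed by $(Y,Z)$, where along $\partial\mathcal N$ the field $Y$ is radial and $Z$ is tangent to the circles. We foliate $\mathcal N$ by its disks.

**The core –** A wedge of circles generating $\pi_1(M_0)$ has a neighbourhood $P\times\mathbb R^{n-2}$, with $P$ an open planar surface. By (A3) and $n\ge25$, this neighbourhood contains an open set
$$A\times N\times\mathbb R,\qquad N=P\times\mathbb R^{n-14}.$$
Write $y$ for the last coordinate. Let $D\subset N$ be a compact domain which is a regular neighbourhood of a graph and a deformation retract of $N$. Let $r\in\mathbb R$ be a coordinate on a two-sided collar of $\partial D$, with $r\le0$ on $D$. Put $D'=D\cup\{0\le r\le1\}$.

In the $(r,y)$-plane consider
$$v=(1-\rho(y))\,\partial_y+2\rho(y)\,\big(r\partial_r+(y+2)\partial_y\big),$$
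where $0\le\rho\le1$, with $\rho=1$ for $y\le-3/2$ and $\rho=0$ for $y\ge-5/4$. All its orbits emanate from the source $o=(0,-2)$.

Choose a curve $c$ transverse to $v$ which leaves $(0,-1)$ horizontally to the left, spirals once around $o$, and ends along the ray $\{y=1,\ r\le1\}$. Let $\Pi$ be the region containing $o$ which is bounded by $c$, the segment $\{0\}\times[-1,0]$ and the ray $\{y=0,\ r\le0\}$. The field $v$ enters $\Pi$ through this last ray, is tangent to the segment, and exits through $c$. Every nonconstant orbit in $\Pi$ reaches $c$. Set
$$B=A\times\big((\partial D\times\Pi)\cup(D\times[0,1])\big).$$
It contains the *slab* $A\times D'\times[0,1]$.

Extend $v$ by $\partial_y$ over $D\times[0,1]$. Let $Y_B=v+\chi(r,y)T$, where $\chi$ is supported near $o$ and equals 1 on a small disk $\Delta_o$ centered at $o$. Then $[Y_B,X]=-2\chi X$, so $Y_B$ and $X$ span a foliation of $B$. On the tube $\mathcal T=A\times\partial D\times\Delta_o$ it is the foliation of §3.2 with $\varepsilon=0$.

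The set $B$ is a regular neighbourhood of a polyhedron of dimension 12. After a homotopy we may therefore assume that $(Y,Z)=(Y_B,X)$ near $B$. For the same reason, $V=\overline{M_0\setminus B}$ is connected and has the same fundamental group as $M_0$. It is thus an admissible cobordism with a formal foliation:

- its top is $A\times D\times\{0\}$;
- its side is $A\times\partial D\times[-1,0]$;
- its bottom consists of $\partial\mathcal N$ and the rest of $\partial B$, and contains the upper face $A\times D'\times\{1\}$ of the slab.

**Closing up –** Place the flow boxes $b_l$ of Lemma 4.3 on the upper face of the slab. Apply Proposition 5.1 to $V$ with these boxes and with genus $g+4$. On the top of $V$, the homotopy gives a path of flows $Z_\tau$ from $X$ to the trace $Z_1$, constant near the boundary.

Insert a collar $A\times D\times[0,1]$ between the top of $V$ and the slab. Then $\xi$ is homotopic to a plane field which is integrable outside the collar and equals $\langle\partial_y,Z_{1-y}\rangle$ on it.

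By Proposition 4.2, we may replace this path by $(\varphi_\sigma)_*Z_1$ followed by a short segment from $X'$ to $X$. We choose $X'$ so close to $X$ that Lemma 4.3 applies. Over the first part of the path, the plane field is homotopic relative to the boundary to a foliation, namely the image of $\langle\partial_y,Z_1\rangle$ under $(p,y)\mapsto(\varphi_y(p),y)$. Push the short segment into the slab, and replace the plane field on the slab by the foliation of Lemma 4.3.

The trace on the upper face has now changed, but only inside the boxes $b_l$, where it is a connection. Extend it over the blocks $\Sigma_{g+4}\times U_l$ by Lemma 2.1, keeping it horizontal on the rest of $\partial\Sigma_{g+4}$.

We obtain a foliation $\mathcal F_1$ of $M$, with blocks $\Sigma_{g+2}\times U_l$. The last changes are $C^0$-small on the slab and are changes of connection on the blocks. So $\mathcal F_1$ is homotopic to $\xi$.

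**Completeness –** Let $W=\overline{M\setminus\mathcal T}$. We check that the blocks form a complete system for $\mathcal F_1|_W$.

From any point of $\mathcal N$ or of $B\cap W$, a leafwise path in $W$ leads to $V$. Inside $V$, follow a path to the top given by Proposition 5.1. If it enters some $\Sigma_{g+4}\times\operatorname{Int}U_l$, we are done by the remark after Lemma 2.1. Otherwise it is a leafwise path for $\mathcal F_1$, and it continues through the collar and the slab to $A\times D\times\{1\}$. There the trace equals $X$ outside the boxes, so its orbit enters the interior of a box, and hence a block.

**Removing the last invariant set –** On $\mathcal T$, take the foliation of §3.2 with a small $\varepsilon\ne0$. By Lemma 4.4, its trace extends to a foliation of $W$ with a complete system of genus $g$. The homotopy class is unchanged. Every leaf in $\mathcal T$ now reaches $W$, so the system is complete in $M$. ∎

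### 7.2. Proof of Theorem C

Start from $\mathcal F_0$ given by Lemma 6.1, with its reserve and with one block whose plaques are disks. This is a configuration, since the leaves are noncompact.

At stage $k$, do the following for each essential block $S\times U$. There are finitely many ways to choose an annulus, a pair of pants or a two-holed torus for each boundary circle of $S$. Take disjoint balls in $U$, one for each choice. Treating them one at a time, realize the choice by Lemma 6.2 and then apply Lemma 6.3 with $R=k$. Take the perturbations so small that the foliations converge in $C^\infty$ to a foliation $\mathcal F\in\mathcal U$, as close to $\mathcal F_0$ as desired. Property (1) holds for $\mathcal F$.

By the classification of open surfaces [Ri], every noncompact connected orientable surface is obtained from a disk by an infinite sequence of such choices. The sequence determines blocks $S_k\times U_k$, with the $S_k$ increasing and the closed balls $U_k$ decreasing. Let $u\in\bigcap U_k$.

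The plaque $S_k\times\{u\}$ is retained by all later perturbations, so it is tangent to $\mathcal F$. It contains the leafwise ball of radius $k$ about its base point. Hence $\bigcup_kS_k\times\{u\}$ is an entire leaf. It is homeomorphic to the given surface, because Lemma 6.3 only inserts annuli. This proves (3).

In particular some leaf is a disk. Let $O_R$ be the set of points at which every leafwise loop of length at most $R$ is contractible in its leaf. It is open, by Ascoli's theorem and because a leafwise null-homotopy lifts to nearby leaves. It is dense, because it contains the disk leaf. So the union $\bigcap_{R\in\mathbb N}O_R$ of the simply connected leaves is residual, which proves (2). ∎

### 7.3. Proof of Theorem A

Apply Theorem B with $g=q+2$, and then Theorem C. Nearby plane fields are homotopic. ∎

## Appendix A. Making a flow transverse to a hyperplane field

We prove Lemma 4.1. Families of small transverse loops were used by Laudenbach [La], and small positive loops of diffeomorphisms by Hedicke [He]. Here we run such loops very fast inside the levels of a function.

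**Lemma A.1.** *Let $\beta$ be a nonsingular 1-form such that $d\beta$ has rank at least 4 on $\ker\beta$. Let $t$ be a coordinate function on a chart, and let $K$ be a compact subset of the chart on which $\beta\wedge dt\ne0$. For all $\delta,C>0$ there is an isotopy $\psi^\sigma$, supported in the chart, such that*
$$(\psi^\sigma)^*\beta=\beta+h_\sigma\,dt+\epsilon_\sigma,\qquad h_\sigma\ge0,\qquad|\epsilon_\sigma|<\delta,\qquad h_1\ge C\ \text{ on }K,$$
*with $h_\sigma$ and $\epsilon_\sigma$ supported in the chart.*

*Proof.* Restricting a 2-form to a hyperplane lowers its rank by at most 2. So along $K$, the form $d\beta$ is nonzero on $\ker\beta\cap\ker dt$. Cover $K$ by the interiors of finitely many closed balls carrying fields $e_1,e_2,e_3$ tangent to the levels of $t$, with
$$\beta(e_1)=\beta(e_2)=0,\qquad\beta(e_3)=1,\qquad d\beta(e_1,e_2)=2.$$
Such fields exist on the same balls for every form whose restrictions to the levels are $C^1$-close to those of $\beta$. It is therefore enough to treat a compact subset of the interior of one ball, changing these restrictions arbitrarily little. The balls can then be treated in succession.

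For $x$ in the ball define, in the coordinates of the chart,
$$j_x(u,v)=x+u\,e_1(x)+v\,e_2(x)+k_x(u,v)\,e_3(x),$$
where $k_x$ is a quadratic form. To first order, $j_x^*\beta$ is the sum of $dk_x$ and a linear form with differential $2\,du\wedge dv$. So there is a unique $k_x$, smooth in $x$, for which
$$j_x^*\beta=u\,dv-v\,du+O(u^2+v^2).$$

Let $a\ge0$ be a $C^\infty$-small function supported in the ball and positive on the compact set. Put
$$\psi_s(x)=j_x\big(a(x)\cos s,\ a(x)\sin s\big).$$
These are diffeomorphisms $C^\infty$-close to the identity. They preserve $t$, and
$$\beta(\partial_s\psi_s)=a^2+O(a^3)\ge a^2/2.$$

For any $m>0$, the map $\psi(x)=\psi_{mt(x)}(x)$ is a diffeomorphism, since it restricts to one on each level. Moreover
$$\psi^*\beta=\big(\psi_s^*\beta+m\,\beta(\partial_s\psi_s)\,dt\big)\big|_{s=mt}.$$
The first term is close to $\beta$, and its restrictions to the levels are $C^1$-close to those of $\beta$, independently of $m$. So choose $a$ small, and then $m$ large. Replacing $a$ by $\sigma a$ gives the isotopy. ∎

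*Proof of Lemma 4.1.* Subdivide $[0,1]$ into intervals $J=[\tau_0,\tau_1]$ so short that the following holds. The set where $Z_\tau$ varies is covered by finitely many compact sets $K_i$. Each lies in a chart in $\operatorname{Int}N$ with a coordinate $t_i$ such that $dt_i(Z_\tau)>0$ for all $\tau\in J$.

Suppose that $\beta=\varphi^*\alpha$ is positive on $Z_{\tau_0}$. We shall isotope $\beta$, keeping this property, until it is positive on $Z_\tau$ for all $\tau\in J$. We can then let $\tau$ advance to $\tau_1$, and the lemma follows by induction on the intervals.

Assume that this has been achieved on $K_1\cup\dots\cup K_{i-1}$. Consider the compact set of points of $K_i$ where $\beta(Z_\tau)\le0$ for some $\tau\in J$. At such a point $\beta$ is not a positive multiple of $dt_i$. It is not a negative multiple either, since $\beta(Z_{\tau_0})>0$. So this set has a compact neighbourhood $K$ on which $\beta\wedge dt_i\ne0$.

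Apply Lemma A.1 to $K$. The term $h_\sigma dt_i$ is nonnegative on every $Z_\tau$ with $\tau\in J$. So for small $\delta$, the form stays positive on $Z_{\tau_0}$ everywhere. It also stays positive on all these $Z_\tau$ over the compact set $K_1\cup\dots\cup K_{i-1}\cup\overline{K_i\setminus K}$. For large $C$ it becomes positive on them over $K$ as well. This completes the induction on $i$. ∎
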